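\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,a4wide}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Mst}{\mathfrak{M}}
\newcommand{\Msp}{\mathcal{M}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\IC}{\mathbf{IC}}
\newcommand{\BPS}{\mathbf{BPS}}
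\newcommand{\bI}{\mathbf{I}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\newcommand{\pD}{{}^{p}D}
\newcommand{\git}{/\!\!/}
\newcommand{\oQ}{\overline{Q}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\FreeLie}{FreeLie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[BPS motives in any characteristic]{BPS motives for Higgs bundles and other 2-Calabi--Yau categories in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct intersection motives for coarse moduli spaces of objects in 2-Calabi--Yau categories, and we express the motive of the moduli stack in terms of them. The formula is an isomorphism of Voevodsky motives over the coarse space and holds in every characteristic. For Higgs bundles, character stacks, sheaves on K3 or abelian surfaces and $g$-loop quivers it is the free Lie algebra formula conjectured by Davison. Over $\CC$, its E-series in rank 2 is a theorem of Schlegel Mejia, and its Hodge realisation is a theorem of Davison, Hennecart and Schlegel Mejia.
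\end{abstract}
\maketitle

\section{Introduction}

Let $p\colon\Mst\to\Msp$ be the morphism from the stack of objects of a 2-Calabi--Yau (2CY) abelian category to its coarse moduli space. Over $\CC$, the compactly supported cohomology of $\Mst$ can be recovered from the intersection cohomology of $\Msp$. Schlegel Mejia \cite{SM} proved this for E-series, and for twice a primitive class, in four families of examples. Davison, Hennecart and Schlegel Mejia \cite{DHS1,DHS2} then proved it for all classes, in mixed Hodge modules.

We show that the formula is induced by algebraic cycles and that it holds in every characteristic. To state this one needs a motive underlying intersection cohomology. For a general variety its existence is a conjecture of Corti and Hanamura \cite{CH}. For the spaces considered here we construct it.

\subsection{Motives of moduli spaces of Higgs bundles}

Let $k$ be an algebraically closed field of any characteristic. We write $\DM(Y)$ for the category of motives over $Y$ with rational coefficients. Put $h_c(\mathfrak X)=(\mathfrak X\to\mathrm{pt})_!\QQ$ and
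\[
\LL=h_c(\Aone)=\QQ(-1)[-2],\qquad \HH=h_c(B\Gm)\otimes\LL=\bigoplus_{j\geq0}\LL^{-j}.
\]
An \emph{intersection motive} $\IC(Y)$ is a certain Chow motive over $Y$ whose $\ell$-adic realisation, for every $\ell\neq\operatorname{char}k$, is the perverse intersection complex (Definition~\ref{def-IC}). We put $ih_c(Y)=(Y\to\mathrm{pt})_!\IC(Y)$.

Let $\Mst_n\to\Msp_n$ be the moduli stack and the coarse moduli space of semistable Higgs bundles of rank $n$ and degree $0$ on a smooth connected projective curve of genus $g\geq2$ over $k$.

\begin{theorem}\label{thm-free}
Every $\Msp_n$ has an intersection motive, and there is an isomorphism of graded objects of $\DM(k)$
\[
\bigoplus_{n\geq0}h_c(\Mst_n)\otimes\LL^{(1-g)n^2}\cong
\Sym\Big(\FreeLie\Big(\bigoplus_{n\geq1}ih_c(\Msp_n)\Big)\otimes\HH\Big).
\]
The same holds in each of Settings 1--4 below.
\end{theorem}

Over $\CC$ the Hodge realisation is the formula conjectured in \cite{Da1}. The part of degree $2$ reads
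\[
h_c(\Mst_2)\otimes\LL^{4-4g}\cong\big(ih_c(\Msp_2)\oplus\Lambda^2ih_c(\Msp_1)\big)\otimes\HH\ \oplus\ \Sym^2\big(ih_c(\Msp_1)\otimes\HH\big),
\]
and its E-series is the main theorem of \cite{SM}.

\subsection{Other settings}

These are the settings of \cite{SM}, now for all $n$ and over $k$. In each of them $g\geq2$, and objects of $\Mst_n$ and $\Mst_m$ have Euler pairing $(2-2g)nm$.

\begin{setting}[Higgs bundles]
Fix a curve of genus $g_0\geq2$ and coprime integers $r\geq1$ and $d$. Then $\Mst_n$ parametrises semistable Higgs bundles of rank $nr$ and degree $nd$, and $g=r^2(g_0-1)+1$.
\end{setting}

\begin{setting}[Character stacks]
Fix $g_0\geq2$ and a primitive $r$th root of unity $\zeta\in k$. Then $\Mst_n$ parametrises solutions of $\prod_{i=1}^{g_0}A_iB_iA_i^{-1}B_i^{-1}=\zeta$ in $\GL_{nr}$ up to conjugation, and $g=r^2(g_0-1)+1$.
\end{setting}

\begin{setting}[K3 and abelian surfaces]
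Fix a polarised K3 or abelian surface and a primitive Mukai vector $\mathbf v$ with $\mathbf v^2=2g-2>0$. Then $\Mst_n$ parametrises semistable sheaves of class $n\mathbf v$ whose stable factors have classes in $\mathbb N\mathbf v$. If the polarisation is generic for $n\mathbf v$, the last condition is automatic and $\Msp_n$ is projective. In that case $ih_c(\Msp_n)$ is a Chow motive over $k$.
\end{setting}

\begin{setting}[The $g$-loop quiver]
Here $\Mst_n$ parametrises $n$-dimensional modules over the preprojective algebra of the quiver with one vertex and $g$ loops.
\end{setting}

\subsection{BPS motives}\label{sec-BPS}

Theorem~\ref{thm-free} is a special case of a statement with no condition on the sign of the Euler form. Let $\sC$ be the category of finite-dimensional modules over a finitely generated $k$-algebra, or the category of Gieseker semistable sheaves with a fixed reduced Hilbert polynomial on a projective $k$-scheme. We also allow any Serre subcategory of these whose objects form an open substack.

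The stack of objects $\Mst=\coprod_n\Mst_n$ is graded by dimension or by multiplicity, and each $\Mst_n$ is of finite type. The points of the GIT quotient $\Msp$ are the semisimple objects. We make two assumptions, over every algebraically closed extension $\Omega$ of $k$.
\begin{enumerate}
\item[(A)] $\sC$ is a full, extension-closed, abelian subcategory of the heart of a t-structure on an $\Omega$-linear triangulated category. For $E,F\in\sC$ there are traces on $\Ext^2$ making the pairings $\Ext^i(E,F)\times\Ext^{2-i}(F,E)\to\Omega$ perfect and graded symmetric. The Euler form $\chi$ is locally constant on $\Mst\times\Mst$.
\item[(B)] $\Mst$ is smooth at simple objects.
\end{enumerate}

\begin{example}\label{ex}
The assumptions hold for the following categories, and so in Settings 1--4.
\begin{enumerate}
\item Modules over the preprojective algebra $\Pi_Q$ of any quiver, with $\Ext$ taken over the derived preprojective algebra.
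\item Semistable Higgs bundles of fixed slope on any smooth projective curve, viewed as sheaves on the compactified cotangent bundle.
\item The representations of Setting 2.
\item Semistable sheaves with fixed reduced Hilbert polynomial on a K3 or abelian surface, for any polarisation.
\end{enumerate}
Assumption (A) is Serre or Poincar\'e duality. In the first three cases (B) holds because the moment map, or the product of commutators, takes values in the traceless, or unimodular, matrices and is a submersion onto them at simple objects. In the fourth it is a theorem of Mukai \cite{Mu}.
\end{example}

The direct sum map $\oplus\colon\Msp\times\Msp\to\Msp$ is finite. Indeed it is quasi-finite, for sheaves the spaces $\Msp_n$ are projective, and for free algebras it is a homogeneous map of cones; the other cases follow by restriction. So $M\boxdot N=\oplus_*(M\boxtimes N)$ is a symmetric monoidal structure on $\DM(\Msp)$ preserving Chow motives. We want to compute
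\[
K=p_!\QQ\otimes\LL^{\chi/2}\in\DM(\Msp),
\]
where $\chi$ is the locally constant even function $E\mapsto\chi(E,E)$.

Index the connected components $\Msp^s_a$ of the simple locus by $a\in\Sigma$, and let $\Msp_a$ be their closures. By (B), $\Msp^s_a$ is smooth of dimension $2g_a=2-\chi(a,a)$. Let $\Phi$ consist of the pairs $(a,1)$ with $a\in\Sigma$ and the pairs $(a,m)$ with $g_a=1$ and $m\geq2$. Put $\langle(a,m),(a',m')\rangle=mm'\chi(a,a')$, and call $\alpha\in\Phi$ \emph{real} if $\langle\alpha,\alpha\rangle=2$.

Given vector spaces $E_\alpha$, with $E_\alpha=\QQ$ for real $\alpha$, let $\mathfrak n(E)$ be the Lie algebra they generate subject to the relations
\[
[E_\alpha,E_\beta]=0\ \text{ if }\langle\alpha,\beta\rangle=0,\qquad
\operatorname{ad}(E_\alpha)^{1-\langle\alpha,\beta\rangle}E_\beta=0\ \text{ if $\alpha$ is real and }\beta\neq\alpha.
\]
This is the positive half of a generalised Kac--Moody algebra. Each multihomogeneous piece is a sum of tensor products of Schur functors of the $E_\alpha$, with symmetric powers for real $\alpha$. So $\mathfrak n$ can be evaluated in $(\DM(\Msp),\boxdot)$.

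\begin{theorem}\label{thm-main}
Assume \textup{(A)} and \textup{(B)}.
\begin{enumerate}
\item Every $\Msp_a$ has an intersection motive.
\item Let $E_{(a,m)}$ be the direct image of $\IC(\Msp_a)$ under $x\mapsto x^{\oplus m}$, and put $\BPS=\mathfrak n(E)$. Then
\[
K\cong\Sym_\boxdot(\BPS\otimes\HH)\quad\text{in }\DM(\Msp).
\]
\end{enumerate}
\end{theorem}

Section~\ref{sec-app} gives a version over fields that are not algebraically closed, and shows that the local intersection cohomology of the $\Msp_a$ is independent of $\ell$ and of the characteristic.

Over $\CC$, the counterpart of (2) in mixed Hodge modules is proved in \cite{DHS1,DHS2}; see \cite{BDIKP} for cohomological integrality on more general complex stacks. The isomorphism of \cite{DHS1,DHS2} comes from the Hall product. Ours is a non-canonical isomorphism of objects, and we do not lift the product. When $\Msp_a$ has a semismall resolution, a Chow motive realising its intersection complex is given by de Cataldo and Migliorini \cite{dCM}. This covers O'Grady's ten-dimensional example, whose motive is studied in \cite{FFZ}.

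The proofs in \cite{DHS1,DHS2} reduce to preprojective algebras by Davison's formality theorem \cite{Da2}, which is a result in characteristic $0$. We keep the higher order terms in the local equations. We first show that the fibres of $p$ have pure Tate motives which do not depend on these terms. A deformed Nakajima variety then supplies the intersection motives. Artin vanishing determines the $\ell$-adic realisation of $K$ locally, and weights allow us to globalise and to lift to motives. Two results on complex quivers, from \cite{MR,DM} and \cite{DHS2}, are used as input. They are stated in Section~\ref{sec-comp}, and the second is not needed for the formula in Settings 1--4.

\subsection{Notation}
We write $X/G$ for a quotient stack and $X\git G$ for an affine GIT quotient. We fix a prime $\ell\neq\operatorname{char}k$ and write $M_\ell$ for the $\Ql$-adic realisation of a motive $M$. Universal homeomorphisms induce equivalences on motives and on $\ell$-adic sheaves, and we suppress them.

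\section{Motives}\label{sec-motives}

\subsection{Weights}
We use the six operations on Beilinson motives \cite{CD1}, their extension to stacks \cite{Kh}, and their compatibility with realisation \cite{CD2}. Constructible motives are compact, morphisms between them spread out from generic points, and geometric stalks detect isomorphisms.

Constructible motives carry a weight structure whose heart consists of the Chow motives \cite{Bo,He}. The functors $f^*,f_!$ preserve weights $\leq0$, the functors $f^!,f_*$ preserve weights $\geq0$, and these conditions can be tested on a stratification. The motive $\LL$ has weight $0$.

If $M$ has weights $\leq0$ and $C$ has weights $\geq0$, then $\Hom(M,C[1])=0$. In that case \emph{every morphism $M\to C$ given at the generic points extends}. Indeed it spreads out to a dense open subset, and if $\iota$ is the inclusion of the complement, the obstruction lies in $\Hom(\iota^*M,\iota^!C[1])=0$.

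\subsection{Motives of stacks}
Let $f\colon\mathfrak X\to Y$ be a morphism from a quotient stack to a variety, and let $\mathcal V$ be a vector bundle on $\mathfrak X$. Let $\mathfrak X_w\subset\mathcal V^{\oplus w}$ be open substacks which are separated schemes, which satisfy $\mathfrak X_w\times_{\mathfrak X}\mathcal V\subset\mathfrak X_{w+1}$, and whose complements have fibrewise codimension tending to infinity. For a quotient of a linearised quasi-projective scheme by $\GL_N$ one can take the spanning tuples in the standard bundle. The Borel construction of Totaro and Morel--Voevodsky gives
\begin{equation}\label{eq-Borel}
f_!\QQ=\colim_w M_w,\qquad M_w=(\mathfrak X_w\to Y)_!\QQ\otimes\LL^{-w\operatorname{rk}\mathcal V}.
\end{equation}
Each $M_w$ has weights $\leq0$. So does the cone of $M_w\to M_{w+1}$, since it is a twist of the compactly supported motive of the complement of $\mathfrak X_w\times_{\mathfrak X}\mathcal V$. In any range of degrees bounded below, the realisations of the $M_w$ stabilise to $f_!\Ql$. Realisations of non-constructible motives are understood in this degreewise sense.

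\subsection{Even motives}
We call a motive \emph{even} if each geometric stalk has the form $\bigoplus_jV_j\otimes\LL^j$ with the $V_j$ finite-dimensional. The $V_j$ are its \emph{multiplicity spaces}.

Over a field $F$, the group $\Hom(\LL^j,\LL^{j'})$ is $\QQ$ if $j=j'$ and is zero otherwise. For an even motive $M$ over $F$, the space $V_j=\Hom(\LL^j,M_{\overline F})$ is a Galois representation with finite image, that is, an Artin motive. By Galois descent there is a map $\bigoplus V_j\otimes\LL^j\to M$, and it is an isomorphism. Morphisms of even motives over $F$ are therefore families of Galois equivariant maps of multiplicity spaces. In particular, over any base, \emph{a morphism of even motives is an isomorphism if its realisation is}.

\begin{lemma}\label{lm-extend}
Let $M$ be a twist by a power of $\LL$ of a motive \eqref{eq-Borel}, and suppose that $M$ is even. Let $C$ be a Chow motive on a closed subset of $Y$ with set of generic points $\eta$, such that $C_\eta$ is even. Then every morphism $M_\eta\to C_\eta$ extends to a morphism $M\to C$.
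\end{lemma}
\begin{proof}
Restrict the morphism to $M_w$, and extend it to $M_w\to C$ by weights. It then extends successively to $M_{w+1},M_{w+2},\dots$, because the cones have weights $\leq0$. So it extends to $M$. If $w$ was taken large, the result has the prescribed realisation at $\eta$, and hence is the prescribed morphism there.
\end{proof}

\subsection{Intersection motives}

\begin{definition}\label{def-IC}
Let $Y$ have pure dimension $2m$. An \emph{intersection motive} on $Y$ is a Chow motive $\bI$ with the following properties. Its stalks at the generic points are $\LL^{-m}$. At any other point $y$, the geometric stalks of $\bI$ and of its Verdier dual $\DD\bI$ are finite sums of motives $\LL^j$ with $2j<-\dim\overline{\{y\}}$.
\end{definition}

When $\bI$ and $\DD\bI$ are even, the inequalities say precisely that $\bI_\ell$ is the intersection complex. The next proof is a form of Wildeshaus's construction of intermediate extensions \cite{Wi}.

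\begin{lemma}\label{lm-glue}
An intersection motive is unique up to isomorphism. If one exists on an \'etale cover of $Y$, then one exists on $Y$.
\end{lemma}
\begin{proof}
A generic isomorphism between two intersection motives extends by weights. Its realisation is an isomorphism, and therefore so is the extension.

Suppose $\bI'$ is an intersection motive on an \'etale cover of $Y$. On a smooth dense open subset of $Y$ we can take $\LL^{-m}$. By noetherian induction it suffices to extend an intersection motive $\bI_V$ on a dense open subset $\jmath\colon V\to Y$ across a generic point $\eta$ of the complement $\iota\colon T\to Y$. We may shrink $T$, so assume it is smooth and irreducible of dimension $e$.

Put $F=\iota^*\jmath_*\bI_V$. By uniqueness, $F_{\bar\eta}$ is the cone of a map from $B=(\iota^!\bI')_{\bar\eta}$ to $A=(\iota^*\bI')_{\bar\eta}$. Here $A$ is a sum of $\LL^j$ with $2j<-e$, and by duality $B$ is a sum of $\LL^j$ with $2j>-e$. So the map is zero and $F_{\bar\eta}\cong A\oplus B[1]$.

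Since $\Hom(\LL^j,B[1])=0$, the canonical map $\bigoplus_j\Hom(\LL^j,F_{\bar\eta})\otimes\LL^j\to F_\eta$ descends the inclusion of $A$. Its fibre descends $B$, so it is even. After shrinking $T$ we obtain a triangle $A_T\to F\to B_T[1]$, in which $A_T$ and $B_T$ are sums of smooth Artin motives tensored with the same powers of $\LL$ as before. Let $\bI$ be the fibre of $\jmath_*\bI_V\to\iota_*B_T[1]$. Then $\iota^*\bI=A_T$ and $\iota^!\bI=B_T$. Hence $\bI$ has weight $0$ and satisfies the conditions on stalks.
\end{proof}

\section{The computation}\label{sec-comp}

Put $K'=\Sym_\boxdot(\BPS\otimes\HH)$. This makes sense once we have proved Theorem~\ref{thm-main}(1), in Section~\ref{sec-semismall}.

\subsection{The local model}
Let $x=\bigoplus_{i\in I}S_i^{\oplus d_i}$ be a $k$-point of $\Msp_n$, with the $S_i$ simple and pairwise distinct. Other geometric points are handled by enlarging $k$. Let $\sC_x$ be the category of iterated extensions of the $S_i$.

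The Yoneda square of a class in $\Ext^1(S_i,S_i)$ obstructs a second order deformation of $S_i$, so it vanishes by (B). Thus the pairing on $\Ext^1(\bigoplus S_i,\bigoplus S_i)$ is symplectic, even in characteristic $2$. A symplectic basis identifies the Ext-quiver with the double $\oQ$ of a quiver $Q$, with $g_i$ loops at the vertex $i$. For $e\in\mathbb N^I$ write $R_e=\Rep(\oQ,e)$ and $G_e=\prod\GL_{e_i}$, with Lie algebra $\mathfrak g_e$ and moment map $\mu\colon R_e\to\mathfrak g_e$. We drop the subscript when $e=d$. Note that
\begin{equation}\label{eq-chi}
\dim R_e-2\dim G_e=-\chi(e,e).
\end{equation}

\begin{proposition}\label{prop-local}
\begin{enumerate}
\item The category $\sC_x$ is equivalent to that of nilpotent representations of $\oQ$ satisfying one formal relation $\rho_i$ at each vertex, where $\rho_i$ is the preprojective relation plus terms of degree $\geq3$. Up to nilpotents, $p^{-1}(x)$ is the stack $\Lambda_d$ of such representations of dimension $d$.
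\item There are a $G$-variety $U$, pulled back from $R$ along an affine \'etale neighbourhood of $0\in R\git G$, and an equivariant map $r\colon U\to\mathfrak g$ with $r-\mu$ of order $\geq3$ at $0$, with the following property. For $X=r^{-1}(0)$ and $Y=X\git G$, the map $X/G\to Y$ is the pullback of $p$ to an \'etale neighbourhood $(Y,0)$ of $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{A slice.} There are a quiver $Q'$ with a stability condition and a locally closed immersion of $\Mst_n$ into a stack of semistable representations of $Q'$. The immersion is induced by a functor $F$ which is exact and fully faithful on $\sC_x$ and sends the $S_i$ to stable representations. For modules, take a quiver with one vertex. For sheaves, take the Kronecker modules of \cite[\S\S3--5]{ACK}.

Let $Q''\supset\oQ$ be the Ext-quiver of the $FS_i$, and represent its arrows by cocycles. Adding these cocycles to the maps of $\bigoplus FS_i\otimes y_i$ defines an exact functor $\Psi$ from representations $y$ of $Q''$ to representations of $Q'$. It is bijective on $\Hom$ and $\Ext^1$ between the vertex simples. As both categories are hereditary, it identifies nilpotent representations with iterated extensions of the $FS_i$.

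The induced map from $\Rep(Q'',d)/G$ is \'etale at $0$ and preserves the stabiliser there. We apply Luna's fundamental lemma, which holds in all characteristics \cite{BR,AHR}: an equivariant map of affine varieties which is \'etale along a closed orbit, and maps it isomorphically onto a closed orbit, is near that orbit the pullback of an \'etale map of GIT quotients. (For quivers, compare \cite{DZ}.) We obtain a saturated affine neighbourhood $U''$ of $0$ in $\Rep(Q'',d)$. Let $X\subset U''$ be the preimage of $\Mst_n$. After shrinking $U''$ it is closed, with ideal $\mathfrak a$, and $X/G\to X\git G$ is an \'etale base change of $p$.

\emph{Formal equations.} Since $F$ is exact and fully faithful and preserves simple objects, $F\sC_x$ is closed under subquotients among the iterated extensions of the $FS_i$. So it corresponds to the nilpotent representations killed by a closed ideal $J$ of the completed path algebra of $Q''$.

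Comparing $\Ext^1$ shows that $J$ contains a series $\rho_c=c+(\text{degree}\geq2)$ for each arrow $c$ outside $\oQ$. These eliminate those arrows. Minimal relations in the arrows of $\oQ$ are dual to the groups $\Ext^2_{\sC_x}(S_i,S_{i'})$, and their quadratic parts are dual to the Yoneda product. Because $\sC_x$ is closed under extensions, these groups embed in $\Ext^2(S_i,S_{i'})=\delta_{ii'}k$. This gives the relations $\rho_i$, with $\rho_i=0$ at a vertex without arrows.

Let $y$ be a point of $U''$ centred at $0$, with values in an Artinian local $k$-algebra $A$. It lies in $X$ if and only if the representation over $k$ underlying $\Psi(y)$ lies in $F\sC_x$. Indeed, the $A$-action and its flatness pass through the exact fully faithful functor $F$. Hence the matrix entries of the $\rho_c$ and the $\rho_i$ generate $\mathfrak a\widehat{\mathcal O}_{U'',0}$.

\emph{Algebraic equations.} Let $\widehat{\mathcal O}$ be the completion of $k[U'']^G$ at the origin. Covariants form a finite graded module over the invariants, so each $\rho$ converges to a covariant on $\widehat U=U''\times_{U''\git G}\operatorname{Spec}\widehat{\mathcal O}$. Every non-empty closed $G$-stable subset of $\widehat U$ contains $0$, so two $G$-stable ideals which agree at $0$ are equal. The entries of the $\rho$'s therefore generate $\mathfrak a$ on all of $\widehat U$. Restricting to the nullcone proves (1).

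By flatness, each $\rho$ lies in the completion of the module of covariants with entries in $\mathfrak a$. Approximate the $\rho$'s to high order by elements $r_c,r_i$ of these modules. By Nakayama's lemma their entries generate $\mathfrak a$ near $0$, hence on a saturated neighbourhood. The subscheme $U=\{r_c=0\}$ is \'etale over $R$ at $0$. Shrink it using the fundamental lemma, and put $r=(r_i)$.
\end{proof}

For $w\geq2$ let $\mathsf F$ be the space of pairs $(u,v)$, where $u=(u_i\colon k^w\to k^{d_i})$ and $v=(v_i\colon k^{d_i}\to k^w)$. Consider
\begin{equation}\label{eq-N}
\pi\colon N=\{r+uv=0,\ u\text{ generates}\}/G\longrightarrow N_0=\{r+uv=0\}\git G,
\end{equation}
where both loci lie in $U\times\mathsf F$ and ``generates'' refers to the representation of $\oQ$. This is a GIT quotient for the determinant character, so $\pi$ is projective. Put $\nu=w\sum d_i-\chi(d,d)/2$. In the \emph{quadratic case} $(U,r)=(R,\mu)$, the space $N$ is a Nakajima variety \cite{Na}. It is smooth of dimension $2\nu$, because $G$ acts freely.

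\subsection{The stratification}
The \emph{type} $\tau$ of $x$ is the multiset of pairs $(a_i,d_i)$, where $S_i\in\Msp^s_{a_i}$. Let $\Gamma_\tau$ be the group of permutations of $I$ preserving these pairs, and let $\mathcal S_\tau$ be the locus of points of type $\tau$. The map
\[
s_\tau\colon\prod_{i\in I}\Msp_{a_i}\longrightarrow\Msp,\qquad(x_i)\longmapsto\bigoplus x_i^{\oplus d_i}
\]
is finite. Comparing lengths shows that $s_\tau^{-1}(\mathcal S_\tau)$ consists of the tuples of distinct simple objects. Up to universal homeomorphism, $\mathcal S_\tau$ is the quotient of this smooth irreducible variety by the free action of $\Gamma_\tau$. So $\mathcal S_\tau$ is locally closed, of dimension $\dim\tau=\sum2g_i$. Each $\Msp_n$ has finitely many strata.

\subsection{The fibres}

\begin{proposition}\label{prop-fibre}
Let $x$ be a geometric point of type $\tau$.
\begin{enumerate}
\item The stalk $K_x$ is even.
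\item We have $2\dim\Lambda_d+\chi(d,d)\leq-\dim\tau$. Hence $(K_\ell)_x$ lies in degrees $\leq-\dim\tau$. The inequality is strict if $g_i\geq2$ and $d_i\geq2$ for some $i$.
\item Let $\sigma$ lie in the absolute Galois group of a field over which the moduli problem and the point $x$ are defined, and let $\gamma$ be the induced permutation of $I$. The traces of $\sigma$ on the multiplicity spaces of $K_x$ depend only on $(\oQ,d,\gamma)$. In particular $\sigma$ acts trivially if $\gamma=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{A recursion.} Let $\rho_{i,t}$ be obtained from $\rho_i$ by multiplying the part of degree $m$ by $t^{m-2}$. Let $Z_d\subset\Aone\times R_d$ be the reduced variety of pairs $(t,M)$ with $M$ nilpotent and killed by the $\rho_{i,t}$. Let $Z_{d,\varepsilon}$ be the locus on which $M/\rad M$ has dimension vector $\varepsilon$. For $b\in\mathbb N^I$, let $Z_d^b$ be the variety of triples $(t,M,M')$ with $\rad M\subset M'\subset M$ and $\dim M/M'=b$. It has two descriptions.

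First, over $Z_{d,\varepsilon}$ it is a bundle with fibre $\Gr(b,\varepsilon)=\prod\Gr(b_i,\varepsilon_i)$. This fibre is empty unless $\varepsilon\geq b$, and is a point if $\varepsilon=b$.

Second, it is a homogeneous bundle over the Grassmannian of graded subspaces $M'$. Write $\rho_{i,t}=\sum_{c\colon i\to i'}\theta_c\,c$, so that $\theta_c=\pm c^*+(\text{degree}\geq2)$. A point of the fibre is a point $(t,M')$ of $Z_{d-b}$ together with maps $\xi_c\colon k^{b_i}\to M'_{i'}$ such that $\sum_c\theta_c\xi_c=0$ for each $i$. By Nakayama's lemma, the map $(\theta_c)\colon\bigoplus_cM'_{i'}\to M'_i$ has image $(\rad M')_i$. So over $Z_{d-b,\varepsilon'}$ the solutions $\xi$ form a vector bundle, of rank
\begin{equation}\label{eq-rank}
b\cdot(d-b)+b\cdot\varepsilon'-\chi(b,d-b).
\end{equation}

\emph{Proof of} (1). Call a variety $f\colon Z\to\Aone$ \emph{Tate} if $f_!\QQ$ lies in the thick subcategory generated by the $\LL^j$. If two among a variety, a closed subset and its complement are Tate, so is the third. An affine, Grassmann or flag bundle is Tate if and only if its base is.

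The same holds for a $\Gm$-torsor. If the torsor is Tate, its Chern class acts invertibly on the motive of the base modulo Tate objects. This class is nilpotent, so the base is Tate. The converse is clear. Passing through the flag bundle extends this to $\GL_m$-torsors.

We claim that all $Z_{d,\varepsilon}$ are Tate. This is clear for $d=0$. Let $d\neq0$. By induction on $d$ and the second description, $Z_d^b$ is Tate for $b\neq0$. By descending induction on $b$ and the first description, so is $Z_{d,b}$. As $Z_{d,0}$ is empty, the claim follows.

Let $L\to\Aone$ be the quotient by $G$ of the variety of triples $(t,M,u)$, where $(t,M)\in Z_d$ and $u=(u_i\colon k^w\to M_i)$ generates $M$. The last condition says that $u$ surjects onto $M/\rad M$. Over $Z_{d,\varepsilon}$, such framings form a tower of a Grassmann bundle, a $G_\varepsilon$-torsor and an affine bundle. So $L$ is Tate. Pullback from $\DM(k)$ to $\DM(\Aone)$ is fully faithful, so the motive of $L$ over $\Aone$ is constant. Hence $h_c(L_1)\cong h_c(L_0)$.

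Now $L_0=\pi^{-1}(0)$ in the quadratic case. The scaling action of $\Gm$ on $N$ contracts $N_0$ to the origin. By Bia{\l}ynicki-Birula, $L_0$ is filtered by affine bundles over the components of the fixed locus, which are smooth and projective. Thus $h_c(L_0)$ has weight $0$. Being mixed Tate, it is a finite sum of powers of $\LL$. By \eqref{eq-Borel}, $K_x$ is a colimit over $w$ of twists of $h_c(L_1)$. The multiplicities stabilise because the realisations do. This proves (1).

\emph{Proof of} (2). This is Crawley-Boevey's count by top types \cite[\S6]{CB2}. For a locally closed substack of $\Lambda_d$ put $\delta=\dim+\chi(d,d)/2$. Given $M$, choose $i$ with $b=\dim\Hom(M,S_i)>0$, and let $M'$ be the kernel of $M\to S_i^{\oplus b}$. By \eqref{eq-rank}, passing from $M'$ to $M$ raises $\delta$ by at most $b\dim\Hom(M',S_i)-g_ib^2$.

Repeat this step, keeping the same $i$ for as long as possible. A run $b_1,\dots,b_m$ at the vertex $i$ contributes at most $\sum b_sb_{s+1}-g_i\sum b_s^2$. If $g_i=0$, then $m=1$ and this is $0$. If $g_i\geq1$, it is at most $-1-(g_i-1)\sum b_s^2\leq-g_i$. Every vertex has at least one run, so $\delta(\Lambda_d)\leq-\sum g_i$. If $g_i\geq2$, equality forces a single run with $\sum b_s^2=1$, and so $d_i=1$.

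\emph{Proof of} (3). Let $\Lambda_{d,\varepsilon}$ and $\Lambda_d^b$ be the quotients by $G_d$ of the fibres at $t=1$. These stacks and the maps between them are defined intrinsically in terms of $\sC$. So $\sigma$ acts on them, and permutes the indices by $\gamma$. Using the weight filtration, put
\[
T(\mathfrak X)=\sum_{m,j}(-1)^m\tr\big(\sigma,\Gr^W_{2j}H^m_c(\mathfrak X,\Ql)(j)\big)q^j .
\]
For $\gamma$-invariant $d$ and $b\neq0$, the two descriptions of $\Lambda_d^b$ give
\[
\sum_{\varepsilon\geq b}T(\Lambda_{d,\varepsilon})\,T(\Gr(b,\varepsilon))
=T(BG_b)\sum_{\varepsilon'}q^{b\cdot\varepsilon'-\chi(b,d-b)}\,T(\Lambda_{d-b,\varepsilon'}).
\]
The sums run over $\gamma$-invariant vectors, since the other strata contribute trace zero. The terms $T(\Gr(b,\varepsilon))$ and $T(BG_b)$ depend only on $\gamma$, because $\sigma$ permutes the tautological Chern classes by $\gamma$. The same double induction as before determines $T(\Lambda_d)$ from $(\oQ,d,\gamma)$. By (1), its coefficients are the required traces. Finally, an operator of finite order with the same trace as the identity is the identity.
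\end{proof}

\subsection{The intersection motives}\label{sec-semismall}

\begin{lemma}\label{lm-semismall}
Over a neighbourhood of $0\in N_0$, the variety $N$ of \eqref{eq-N} is smooth of dimension $2\nu$, and $\dim N\times_{N_0}N\leq2\nu$.
\end{lemma}
\begin{proof}
Consider first the quadratic case. Form $Q^+$ by joining a new vertex to each vertex of $Q$ with $w$ arrows. Then $N_0$ is the coarse moduli space of $\Pi_{Q^+}$-modules of dimension $d^+=(d,1)$, and $\chi(d^+,d^+)=2-2\nu$. An open part of the corresponding stack is a $\Gm$-gerbe over $N$. By Proposition~\ref{prop-fibre}(2) for $\Pi_{Q^+}$, the fibres of $\pi$ over a stratum of dimension $s$ have dimension at most $\nu-s/2$. This gives the bound.

In general, let $D\to\Aone$ be the deformation of $U$ to its tangent space $R$ at $0$. The map $t^{-2}r$ is regular on $D$ and restricts to $\mu$ at $t=0$. Construction \eqref{eq-N} gives a projective morphism $\mathcal N\to\mathcal N_0$ over $\Aone$. At $t=0$ it is the quadratic case. Over $\Gm$, after rescaling $v$, it is the constant family with fibre $\pi$. The origin defines a section $o$ of $\mathcal N_0\to\Aone$.

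Consider the locus in $\mathcal N$ where $t^{-2}r+uv$ is not a fibrewise submersion, and the locus in $\mathcal N\times_{\mathcal N_0}\mathcal N$ where the fibre over $\Aone$ has local dimension $>2\nu$. Both are closed, so their images in $\mathcal N_0$ are closed. These images miss $o(0)$, hence they miss $o(t)$ for some $t\neq0$.
\end{proof}

Shrink $N_0$ to this neighbourhood, and shrink $Y$ accordingly. We view $Y$ as the closed subset $u=v=0$ of $N_0$. On $\pi^{-1}(Y)$ all the invariants $v\cdot(\text{path})\cdot u$ vanish, so $v=0$. Conversely, points with $v=0$ lie over $Y$, since the centre of $G$ scales $u$. Thus $\pi^{-1}(Y)$ is the space of generating framings over $X/G$. For
\[
\bP=\pi_*\QQ\otimes\LL^{-\nu},
\]
the restriction $\bP|_Y$ is therefore the $w$th term of a presentation \eqref{eq-Borel} of $K|_Y$. We take $w$ so large that $\bP|_Y\to K|_Y$ induces an isomorphism on $\pH^0$.

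By Lemma~\ref{lm-semismall} and the decomposition theorem \cite{BBD}, $\bP_\ell$ is a semisimple perverse sheaf. A simple summand not supported in $Y$ restricts to an object of $\pD^{\leq-1}(Y)$. Moreover $K_\ell\in\pD^{\leq0}$ by Proposition~\ref{prop-fibre}(2). So the summands of $\bP_\ell$ supported in $Y$ map isomorphically onto $\pH^0(K_\ell)|_Y$, and
\begin{equation}\label{eq-split}
\pH^0(K_\ell)|_Y\text{ is semisimple and is a direct summand of }K_\ell|_Y .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-main}(1)]
We begin as in \cite{dCM}. We have $\End(\bP)=\mathrm{CH}_{2\nu}(N\times_{N_0}N)_\QQ$ by \cite{Ji}. By Lemma~\ref{lm-semismall}, the components of dimension $2\nu$ form a basis of this group, and also of the top Borel--Moore homology. So $\End(\bP)\otimes\Ql=\End(\bP_\ell)$, and likewise over every open subset of $N_0$. In particular $\End(\bP)$ is semisimple.

For a closed subset $Z\subset N_0$, the endomorphisms vanishing away from $Z$ form a two-sided ideal, generated by a central idempotent $e_Z$. Its realisation projects onto the summands supported in $Z$. The self-duality of $\bP$ preserves this ideal, so it fixes $e_Z$.

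Let $Z\subset Y$ be the preimage of $\Msp_a$, and let $Z'\subset Z$ be its non-simple locus. Let $\bI$ be the image of $e_Z-e_{Z'}$. It is a self-dual Chow motive on $Z$. Over the simple locus, $p$ is a $\Gm$-gerbe and $\pi$ is a bundle of projective spaces. It follows that $\bI_\ell$ is the intersection complex of $Z$, and that at the generic points the composite $\bI\to\bP|_Y\to K|_Y$ is the inclusion $\LL^{-g_a}\to\LL^{-g_a}\otimes\HH$.

By Lemma~\ref{lm-extend}, the generic retraction extends to a morphism $K|_Y\to\bI$. The resulting endomorphism of $\bI$ realises to the identity, so it is the identity. Hence $\bI$ is a summand of $K|_Y$, and is even by Proposition~\ref{prop-fibre}(1). So $\bI$ is an intersection motive on $Z$. Now apply Lemma~\ref{lm-glue}.
\end{proof}

\subsection{The top perverse cohomology}
A monomial in the generators $E_\alpha$ is the direct image under some $s_\tau$ of a product of intersection motives. Here the $m$th power of a real generator contributes the single pair $(a,m)$ to $\tau$, and every other factor $E_{(a,m)}$ contributes its own pair $(a,m)$. Distinct monomials give distinct types. Therefore
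\begin{equation}\label{eq-Kprime}
K'=\bigoplus_{\tau,\,j\geq0}C_{\tau,j},\qquad
C_{\tau,j}=\Big(W_{\tau,j}\otimes s_{\tau*}\big(\boxtimes_i\IC(\Msp_{a_i})\big)\Big)^{\Gamma_\tau}\otimes\LL^{-j},
\end{equation}
for finite-dimensional representations $W_{\tau,j}$ of $\Gamma_\tau$. These depend only on $d$, on the matrix $\chi(a_i,a_{i'})$, and on which of the $a_i$ coincide. Each $C_{\tau,j}$ is an even Chow motive with realisation $\mathrm{IC}(\mathcal S_\tau,W_{\tau,j})[2j]$, and $K'$ is even.

We recall the following result. It is the Verdier dual of the description of the BPS algebra as $U(\mathfrak n)$, with the product forgotten.

\begin{theorem}[\cite{DHS2}]\label{thm-DHS}
For the preprojective algebra of any quiver over $\CC$, we have $\pH^0(K_\ell)\cong\Sym_\boxdot(\BPS_\ell)=\pH^0(K'_\ell)$.
\end{theorem}

\begin{proposition}\label{prop-top}
Under \textup{(A)} and \textup{(B)} we have $\pH^0(K_\ell)\cong\pH^0(K'_\ell)$ and $\pH^{-1}(K_\ell)=0$.
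\end{proposition}
\begin{proof}
By \eqref{eq-split}, $\pH^0(K_\ell)$ is locally a direct sum of intermediate extensions. The decomposition by supports is canonical, so it is global. Suppose a support $Z$ has its generic point in $\mathcal S_\tau$. Then $K_\ell$ has cohomology in degree $-\dim Z$ at that point, and Proposition~\ref{prop-fibre}(2) forces $Z=\overline{\mathcal S}_\tau$. The corresponding local system is the generic stalk of $\mathcal H^{-\dim\tau}(K_\ell)$. By Proposition~\ref{prop-fibre}(3) it is a representation of $\Gamma_\tau$ whose character depends only on the Ext-quiver and $d$.

To compute it, take a quiver with one vertex for each distinct component $a$ occurring in $\tau$, with $g_a$ loops at $a$ and $-\chi(a,a')$ edges between distinct $a$ and $a'$. Consider its complex preprojective algebra, and replace each $a$ in $\tau$ by the family of one-dimensional modules at the vertex $a$. This changes neither the Ext-quiver, nor $\Gamma_\tau$, nor $W_{\tau,0}$. By Theorem~\ref{thm-DHS} the representation is $W_{\tau,0}$. This proves the first claim.

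Write $K_\ell|_Y=\pH^0(K_\ell)|_Y\oplus K_-$. At every point of $\mathcal S_\tau$, the stalk of $K_\ell$ has dimension $\dim W_{\tau,0}$ in degree $-\dim\tau$, by Proposition~\ref{prop-fibre}(3). The summand $\mathrm{IC}(\mathcal S_\tau,W_{\tau,0})$ accounts for all of this. There is no cohomology in odd degrees, so the stalk of $K_-$ lies in degrees $\leq-\dim\tau-2$. Thus $K_-\in\pD^{\leq-2}$.
\end{proof}

\begin{remark}
In Settings 1--4 one can avoid Theorem~\ref{thm-DHS}. By Proposition~\ref{prop-fibre}(2), only types with all $d_i=1$ contribute. For these the relations hold on the whole nullcone. The nullcone is a union of linear spaces, one for each total order on $I$, and each attains the bound in (2). The top cohomology is thus the permutation representation on total orders. This is $W_{\tau,0}$, because $\Sym\circ\FreeLie$ is the tensor algebra.
\end{remark}

\subsection{The local formula}
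Let $\widetilde Q$ be $\oQ$ with one more loop at each vertex. Write $\tilde p\colon(R_e\times\mathfrak g_e)/G_e\to\widetilde{\Msp}_e$ for the map to its coarse moduli space, and put $\widetilde K=\bigoplus_e\tilde p_!\Ql[\dim R_e]$.

\begin{lemma}\label{lm-DM}
There are perverse sheaves $\mathcal P_e$ on $\widetilde{\Msp}_e$ such that $\widetilde K\cong\Sym_\boxdot\big(\bigoplus_{e\neq0}\mathcal P_e[1]\otimes\HH_\ell\big)$.
\end{lemma}
\begin{proof}
Over $\CC$ this is the Verdier dual of the relative integrality theorem for a symmetric quiver with zero potential \cite{MR}, \cite[Theorem A]{DM}. There $\mathcal P_e$ is the intersection complex if simple representations of dimension $e$ exist, and is zero otherwise. Both sides are defined over $\overline\QQ$, so the lemma holds in characteristic $0$.

In positive characteristic, apply nearby cycles over the Witt vectors of the algebraic closure of the prime field, and extend scalars to $k$. Nearby cycles preserve perversity and commute with external products and proper direct images \cite[\S4]{Il}. So they commute with $\Sym_\boxdot$. They send $\widetilde K$ to $\widetilde K$, because in \eqref{eq-Borel} we can use the moduli spaces of representations with a generating framing. These are smooth over the base and projective over $\widetilde{\Msp}_e$.
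\end{proof}

\begin{proposition}\label{prop-localformula}
Suppose that $K\cong K'$ on $\Msp_m$ for all $m<n$. Then $K_\ell|_Y\cong K'_\ell|_Y$ for the neighbourhood $Y$ of any closed point of $\Msp_n$.
\end{proposition}
\begin{proof}
\emph{Dimensional reduction.} We use the kernel of Laumon's homogeneous Fourier transform \cite{La}, namely $\mathcal L=\jmath_*\Ql$ for $\jmath\colon\Aone\smallsetminus\{1\}\to\Aone$. It satisfies $R\Gamma_c(\Aone,\mathcal L)=0$. Consequently, if $f$ is a fibrewise linear function on a vector bundle of rank $m$, the $!$-direct image of $f^*\mathcal L$ to the base is $\Ql[-2m]$ on the locus where $f$ vanishes on the fibre, extended by zero.

The variety $(U\times\mathfrak g)\git G$ is \'etale over $\widetilde{\Msp}_d$. It carries the function $f(y,\xi)=\tr(\xi\,r(y))$, and has an affine projection $h$ to $U\git G$. For a complex $M$ on $\widetilde{\Msp}_d$, pull it back and put
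\[
\Theta(M)=h_!(M\otimes f^*\mathcal L).
\]
For a complex on $\coprod\widetilde{\Msp}_e$, we apply $\Theta$ to the part of degree $d$. A subscript $+$ denotes the part of non-zero degree. We claim that, equivariantly for the symmetric group,
\begin{equation}\label{eq-Theta}
\Theta\big(\widetilde K_+^{\boxdot m}\big)\cong(K_{\ell,+})^{\boxdot m}|_Y\qquad(m\geq1).
\end{equation}

Let $\lambda\colon\Gm^m\to G$ run, up to conjugacy, over the ordered decompositions of $d$ into $m$ non-zero parts. The pullback of $\widetilde K_+^{\boxdot m}$ is the $!$-direct image of the constant sheaf, shifted by $\dim R^\lambda$, on $\coprod_\lambda(U^\lambda\times\mathfrak g^\lambda)/G^\lambda$. By equivariance $r$ maps $U^\lambda$ to $\mathfrak g^\lambda$. So the left side of \eqref{eq-Theta} is the $!$-direct image of the constant sheaf on $\coprod_\lambda X^\lambda/G^\lambda$, shifted by $\dim R^\lambda-2\dim G^\lambda$. This stack parametrises objects of $\sC$ lying over $Y$ together with a decomposition into $m$ non-zero summands. The shifts are even and agree with those on the right by \eqref{eq-chi}. This proves the claim.

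\emph{Perversity.} Put $B=\Theta(\mathcal P_d)[1]$. The sheaf $\mathcal L$ is an extension of a skyscraper at $1$, placed in degree $1$, by the constant sheaf. The restriction of a perverse sheaf to the hypersurface $f=1$ lies in $\pD^{\geq-1}$. So $\mathcal P_d\otimes f^*\mathcal L\in\pD^{\geq0}$. As $h$ is affine, Artin's vanishing theorem \cite[\S4.1]{BBD} gives $B\in\pD^{\geq-1}$.

By Lemma~\ref{lm-DM} and the case $m=1$ of \eqref{eq-Theta}, $B$ is a summand of $K_\ell|_Y$. By Proposition~\ref{prop-top} and \eqref{eq-split}, it is therefore a semisimple perverse sheaf.

\emph{Cancellation.} The symmetric function $h_1+h_2+\cdots$ has an inverse under plethysm. Write it as $h_1+A^+-A^-$, where $A^\pm$ are sums of Schur functions of degree $\geq2$. Reading $A^\pm$ as functors, we get
\[
V\oplus A^-(M)\cong M\oplus A^+(M)\qquad\text{whenever }M=\Sym(V)_+ .
\]
Apply this to Lemma~\ref{lm-DM} and use \eqref{eq-Theta}. Apply it also to $K'_\ell$. On $Y$ we obtain
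\begin{align*}
(B\otimes\HH_\ell)\oplus A^-(K_{\ell,+})&\cong K_\ell\oplus A^+(K_{\ell,+}),\\
(\BPS_\ell\otimes\HH_\ell)\oplus A^-(K'_{\ell,+})&\cong K'_\ell\oplus A^+(K'_{\ell,+}).
\end{align*}
The terms $A^\pm$ involve only the $\Msp_m$ with $m<n$, so they are the same in both lines. The first line shows that $K_\ell|_Y$ is a summand of a sum of shifted semisimple perverse sheaves, so it is itself such a sum. We may now cancel, and we find
\[
(B\otimes\HH_\ell)\oplus K'_\ell\cong(\BPS_\ell\otimes\HH_\ell)\oplus K_\ell\quad\text{on }Y.
\]
Taking $\pH^0$ and using Proposition~\ref{prop-top} gives $B\cong\BPS_\ell|_Y$. Cancelling once more proves the proposition.
\end{proof}

\subsection{From the local formula to motives}

\begin{proof}[Proof of Theorem~\ref{thm-main}(2)]
We work on $\Msp_n$ by induction on $n$. The case $n=0$ is trivial. By Proposition~\ref{prop-localformula}, $K_\ell$ and $K'_\ell$ are \'etale locally isomorphic.

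Let $\iota\colon\mathcal S_\tau\to\Msp_n$ be a stratum, with generic point $\eta$. Let $V_{\tau,j}$ be the image of $(\iota^!K_\ell)_{\bar\eta}\to(\iota^*K_\ell)_{\bar\eta}$ on cohomology in degree $-\dim\tau-2j$. In a local decomposition of $K_\ell$, summands with larger support contribute nothing to this image. So $V_{\tau,j}$ is the generic stalk of the part of $\pH^{-2j}(K_\ell)$ with support $\overline{\mathcal S}_\tau$. By Proposition~\ref{prop-fibre}(3), the Galois group of $\eta$ acts on it through $\Gamma_\tau$.

We claim that $V_{\tau,j}\cong W_{\tau,j}\otimes\Ql$ as representations of $\Gamma_\tau$. Choose one simple object $S_a$ in each component $a$, and let $Y$ be the neighbourhood of $\bigoplus_iS_{a_i}^{\oplus d_i}$. The tuple $(S_{a_i})$ defines a $\Gamma_\tau$-fixed point of the smooth variety $Y\times_{\Msp}\prod_i\Msp^s_{a_i}$. The component through this point is irreducible and $\Gamma_\tau$-stable. Its generic point therefore maps to a point $\eta'\in Y$ above $\eta$ whose Galois group surjects onto $\Gamma_\tau$. The isomorphism $K_\ell|_Y\cong K'_\ell|_Y$ identifies the two representations of this Galois group, which proves the claim.

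Morphisms $K_\eta\to(C_{\tau,j})_\eta$ are $\Gamma_\tau$-equivariant maps of rational multiplicity spaces. Over $\Ql$, one such map is an isomorphism on $V_{\tau,j}$. This is a Zariski open condition, so some rational map satisfies it. Extend that map by Lemma~\ref{lm-extend} to $\phi_{\tau,j}\colon K\to C_{\tau,j}$.

For constructible motives $M$ and $C$ we have $\Hom(M,C\otimes\LL^{-j})=0$ for $j\gg0$. Indeed, by adjunction and d\'evissage this reduces to the vanishing of $H^{2j+m}(Z,\QQ(j))$ for $Z$ smooth and $j+m>\dim Z$. So on $\Msp_n$ the direct sum \eqref{eq-Kprime} is also a product, and the $\phi_{\tau,j}$ define a morphism $\phi\colon K\to K'$.

On both sides the perverse cohomology sheaves lie in even degrees, and are sums of intermediate extensions from the strata. The map $\pH^{-2j}(\phi_\ell)$ respects supports. On the part with support $\overline{\mathcal S}_\tau$ it is generically the chosen isomorphism. So $\phi_\ell$ is an isomorphism. Since $K$ and $K'$ are even, $\phi$ is an isomorphism.
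\end{proof}

\section{Applications}\label{sec-app}

\subsection{Local intersection cohomology}

\begin{corollary}\label{cor-stalks}
The stalk of $\bigoplus_a\IC(\Msp_a)$ at a geometric point is a finite sum of powers of $\LL$, with multiplicities depending only on the Ext-quiver and the vector $d$. In particular the local intersection cohomology of the $\Msp_a$ vanishes in odd degrees, and these multiplicities are independent of $\ell$, of the characteristic and of $\sC$.
\end{corollary}
\begin{proof}
Take stalks at the points $\bigoplus S_i^{\oplus e_i}$ for $e\in\mathbb N^I$. This turns $\boxdot$ into the tensor product of $\mathbb N^I$-graded objects, and the relations of $\mathfrak n$ are determined by the form $\chi$ on $\mathbb N^I$. By Theorem~\ref{thm-main}, $K_x$ is the sum of $\bigoplus_a\IC(\Msp_a)_x\otimes\HH$ and of terms determined by the stalks for $e<d$. The multiplicities in $K_x$ depend only on $(\oQ,d)$, by Proposition~\ref{prop-fibre}(3). Now use induction on $d$.
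\end{proof}

\subsection{The free Lie algebra formula}

\begin{proof}[Proof of Theorem~\ref{thm-free}]
In Settings 1--4 all the numbers $\chi(a,a')$ are negative. So $\Phi=\Sigma$, and $\mathfrak n$ is the free Lie algebra.

For the complex $g$-loop quiver, simple modules exist and are dense in every dimension \cite[Theorem 1.2]{CB1}. Every point of $\Msp_n$ thus has the same Ext-quiver and vector $d$ as a point of that example at which the intersection complex is non-zero. By Corollary~\ref{cor-stalks}, the simple locus is dense in $\Msp_n$. Hence the sum of the $\IC(\Msp_a)$ over $\Msp_a\subset\Msp_n$ is an intersection motive for $\Msp_n$. Finally, apply the symmetric monoidal functor $(\Msp\to\mathbb N)_!$ to Theorem~\ref{thm-main}.
\end{proof}

\subsection{Other ground fields}

\begin{corollary}\label{cor-descent}
Let $k$ be the algebraic closure of a perfect field $k_0$. Suppose that the moduli problem is defined over $k_0$, and that the connected components of its simple locus are geometrically connected. Then Theorem~\ref{thm-main} holds over $k_0$.
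\end{corollary}
\begin{proof}
Section~\ref{sec-motives} applies over $k_0$. The local intersection motives of Section~\ref{sec-semismall} are defined over finite extensions of $k_0$, so Lemma~\ref{lm-glue} gives $\IC(\Msp_a)$ over $k_0$.

By hypothesis the strata are defined over $k_0$, and the Galois group of the generic point of $\mathcal S_\tau$ permutes $I$ through $\Gamma_\tau$. By Proposition~\ref{prop-fibre}(3), it acts on the multiplicity spaces of $K$ through $\Gamma_\tau$. So the generic maps chosen in the proof of Theorem~\ref{thm-main}(2) are defined over $k_0$. Extend them over $k_0$ by Lemma~\ref{lm-extend}. The resulting morphism becomes an isomorphism over $k$, by the same proof, and so it is an isomorphism.
\end{proof}

Over a finite field, this determines the trace of Frobenius on the compactly supported intersection cohomology of the $\Msp_n$ in Settings 1--4 from point counts of the stacks, whenever the hypothesis on components holds.

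\begin{remark}
That hypothesis cannot be dropped in general. Take the form over $\mathbb F_q$ of the preprojective algebra of type $A_2$ for which Frobenius exchanges the two simple modules. The only rational point of the fibre over $S_1\oplus S_2$ is the split module, so Frobenius has trace $q/(q^2-1)$ on the stalk of $K$. With the permutation action on the two generators, its trace on the stalk of $K'$ is
\[
\frac{1}{1-q^{-2}}-\frac{1}{1-q^{-1}}=-\frac{q}{q^2-1}.
\]
\end{remark}

\end{document}
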